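\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title[Large data scattering for fractional order]{Large data scattering for Schr\"odinger equations of fractional order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35P25, 42B37}
\keywords{Fractional Schr\"odinger equations, scattering, monotonicity formulas, radial Strichartz estimates.}

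\begin{abstract}
We prove two scattering theorems for $iu_t-|\nabla|^au=\pm F(u)$ with large data. For the defocusing power $|u|^\kappa u$ and weighted data without symmetry, we obtain scattering in the whole short range $\kappa>2/n$, provided $a>1$ and $\frac a{a-1}<n+2a$. This extends the theorem of Tsutsumi and Yajima beyond $a=2$, by means of a substitute for the pseudo-conformal law. For the mass-critical power and Hartree nonlinearities with $\frac{2n}{2n-1}<a<2$, we show that all radial $L^2$ data scatter in the defocusing case, and all those below the ground state mass in the focusing case.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the long time behavior of solutions to
\begin{equation}\label{eq}
iu_t-|\nabla|^au=\mu F(u)\ \text{ in }\R^{1+n},\qquad u(0)=\varphi,
\end{equation}
where $a>1$, and $\mu=1$ (defocusing) or $\mu=-1$ (focusing). The model nonlinearity is $F(u)=|u|^\kappa u$. The range $1<a<2$ gives the fractional Schr\"odinger equations, and $a=4$ gives the biharmonic one. Let $U(t)=e^{-it|\nabla|^a}$. We say that $u$ \emph{scatters} if there are $\varphi_\pm\in L^2$ with $\|u(t)-U(t)\varphi_\pm\|_2\to0$ as $t\to\pm\infty$.

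The perturbative theory of \eqref{eq} in $L^2$ depends on the Strichartz estimate
\begin{equation}\label{str}
\|U(t)\varphi\|_{L^q_tL^p_x}\lesssim\|\varphi\|_2,\qquad \frac aq+\frac np=\frac n2,\quad 2<p,q<\infty .
\end{equation}
It is classical for $a\ge2$ and false for $a<2$. For radial $\varphi$ and $n\geq 2$ it holds exactly when $a\ge\frac{2n}{2n-1}$. This is contained in the work of Cho and Lee \cite{CL}; see also \cite{Sh,GW,Ke}, and \cite{Guo,Sch} for later results with angular regularity. Such estimates were developed for use in nonlinear problems, and they give local solutions and small data scattering. They leave open the behavior of large solutions.

For $a=2$ there are two basic large data theorems at and below the mass-critical power $\kappa=2a/n$. Tsutsumi and Yajima \cite{TY} showed that defocusing solutions with $\varphi\in H^1$, $x\varphi\in L^2$ scatter when $2/n<\kappa<4/n$, and the exponent $2/n$ is optimal \cite{Str,Ba}. At $\kappa=4/n$, all $L^2$ data scatter in the defocusing case, as do those below the ground state mass in the focusing case. This was proved for radial data in \cite{TVZ,KTV,KVZ} and in general by Dodson (see \cite{Do} and its references).

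Much less is known for $a\ne2$. The proof in \cite{TY} relies on the pseudo-conformal law of Ginibre and Velo \cite{GV}, which is special to the Laplacian. There are many results for small data, for instance \cite{GW,HS,HN,Cho}. For large data, scattering has been proved at mass-supercritical powers (see \cite{GSWZ,SWYZ} for $a<2$ and radial data), and at the mass-critical power for $a=4$, $n\ge5$ \cite{PS}. We know of no large data scattering theorem with $a\neq2$ and $\kappa<2a/n$, nor of one with $a<2$ and $\kappa=2a/n$.

We prove counterparts of both theorems. Let
\[
b=\frac a{a-1},\qquad \Sigma=\big\{f:\ \|f\|_\Sigma=\|f\|_{H^{a/2}}+\|\jb x^{b/2}f\|_2<\infty\big\}.
\]
Our main result needs neither symmetry nor smallness.

\begin{thm}\label{thm1}
Let $n\ge1$, $a>1$ and $b<n+2a$. Let $\mu=1$, $F(u)=|u|^\kappa u$, $\kappa>2/n$ and $p=\kappa+2$. For every $\varphi\in\Sigma\cap L^p$, \eqref{eq} has a distributional solution $u\in C(\R;L^2)\cap L^\infty(\R;H^{a/2}\cap L^p)$ which satisfies
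\begin{equation}\label{Lp}
\iint_{\R^{1+n}}|u|^p\,dx\,dt\lesssim\|\varphi\|_\Sigma^2+\|\varphi\|_p^p
\end{equation}
and scatters. More precisely, for some $\delta=\delta(n,a,\kappa)>0$,
\[
\|u(t)-U(t)\varphi_\pm\|_2=O(|t|^{-\delta})\quad\text{as }t\to\pm\infty .
\]
Suppose in addition that $\kappa(n-a)<2a$. Then $u$ is the only solution in this class if $n=1$ or $a\ge2$, and the only radial one if $\varphi$ is radial and $a\ge\frac{2n}{2n-1}$.
\end{thm}

The exponent $2/n$ cannot be lowered when $n\ge2$ (Section \ref{nec}). The hypothesis $b<n+2a$ holds in every dimension if $a>(1+\sqrt3)/2$, and it holds whenever $a\ge\frac{n+2}{n+1}$. It says that the tails $|x|^{-n-a}$, which $U(t)$ creates because $|\xi|^a$ is singular at the origin, belong to $\Sigma$. We do not reach smaller $a$, and we make no claim of uniqueness outside the stated cases.

Our second result concerns the mass-critical nonlinearities
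\begin{equation}\label{crit}
F(u)=|u|^{2a/n}u\quad (q=2+\tfrac{2a}n),\qquad F(u)=(|x|^{-a}*|u|^2)u\quad (q=4).
\end{equation}
For radial data we can dispense with weights and regularity, and we can also treat the focusing sign. Let $P(f)=\frac1q\int F(f)\bar f\,dx$, and let $m_*>0$ be the largest constant such that
\begin{equation}\label{GN}
2P(f)\le\big(\|f\|_2/m_*\big)^{q-2}\,\||\nabla|^{a/2}f\|_2^2\quad\text{for all radial }f\in H^{a/2}.
\end{equation}

\begin{thm}\label{thm2}
Let $n\ge2$ and $\frac{2n}{2n-1}<a<2$. Let $F$, $q$ be as in \eqref{crit} and $\frac aq+\frac np=\frac n2$. Let $\varphi\in L^2$ be radial and $m=\|\varphi\|_2$, and assume $m<m_*$ if $\mu=-1$. Then the radial solution of \eqref{eq} is global and scatters. Moreover, with $C=C(n,a)$,
\[
\|u\|_{L^q_tL^p_x}\le\begin{cases}Cm(1+m)^C&\text{if }\mu=1,\\ Cm/(m_*-m)&\text{if }\mu=-1.\end{cases}
\]
\end{thm}

As is well known (cf.\ \cite{We,FLS}), $m_*=\|Q\|_2$ for a ground state $Q$ of $|\nabla|^aQ+Q=F(Q)$. The focusing solution $e^{it}Q$ does not scatter, so the threshold is sharp. Cho, Hwang, Kwon and Lee \cite{CHKL} introduced the minimal mass of non-scattering radial solutions of the Hartree equation in this range of $a$. Theorem \ref{thm2} determines it. Above the threshold, radial solutions of negative energy for the power nonlinearity blow up in finite time \cite{BHL,ND}. The theorem covers all $a<2$ for which \eqref{str} holds for radial data, except the endpoint $a=\frac{2n}{2n-1}$.

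Each theorem comes from a monotonicity formula. Let $A$ be the generator of dilations, and let $\Phi_0$ be the Legendre transform of $|\xi|^a$. For Theorem \ref{thm1} we start from
\[
t\Big(\||\nabla|^{a/2}u\|_2^2+\frac2p\|u\|_p^p\Big)-\inp{Au}u+\int t\,\Phi_0\Big(\frac xt\Big)|u|^2dx .
\]
For $a=2$ this is a multiple of the pseudo-conformal energy divided by $t$. For every $a$, the nonlinearity contributes exactly $\frac{2-n\kappa}p\|u\|_p^p$ to its derivative. By convexity, its quadratic part has a nonnegative symbol, and the quadratic part of its derivative has a nonpositive principal symbol. The main work is to turn these facts into operator inequalities, since the errors are of the non-integrable size $1/t$. We remove them by a bounded correction of the weight. Convex weights are familiar from Graf's propagation estimates in linear scattering theory \cite{Gr}. Our last step adapts the duality argument of \cite{TY}, with test functions on the wave packet scale as in \cite{IT}.

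For Theorem \ref{thm2} we replace $A$ in the virial identity by a bounded function of $A$. The resulting quantity is scale invariant and controlled by the mass, so no compactness argument is needed. Observables of this type were used by Soffer \cite{So} for linear equations. The errors are measured by the regularity of $u$ under dilations. We obtain this regularity from the gain on dyadic shells found in \cite{Sh,GW,CL}, combined with an incoming/outgoing decomposition as in \cite{Tao,KTV}.

Section \ref{sec2} contains the operator inequalities. In Section \ref{sec3} we prove the linear estimates which come from localizing in space and frequency. The two theorems are proved in Section \ref{sec4}.

We write $A_1\lesssim A_2$ for $A_1\le CA_2$, and $A_1\sim A_2$ if also $A_2\lesssim A_1$. We set $\jb x=(1+|x|^2)^{1/2}$, $\inp fg=\int f\bar g$, $D=-i\nabla$, $L=|D|^a$ and $A=\frac12(x\cdot D+D\cdot x)$. By $\chi$ we denote a smooth radial function with $0\le\chi\le1$, equal to $1$ on $|x|\le1$ and to $0$ on $|x|\ge2$. For dyadic $N$ we put $P_N=\chi(D/N)-\chi(2D/N)$ and $\widetilde P_N=\chi(D/2N)-\chi(4D/N)$.

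\section{Estimates for commutators}\label{sec2}

In this section $a>1$ and $b<n+2a$. The Legendre transform of $|\xi|^a$ is $\Phi_0(x)=(a-1)(|x|/a)^b$. For a real function $\Phi(x)$ we consider
\[
\cQ_\Phi=L-A+\Phi,\qquad \cD_\Phi=(a-1)L+\tfrac1a\,x\cdot\nabla\Phi-i[L,\Phi],
\]
and we write $\cQ_\Phi[f]$, $\cD_\Phi[f]$ for their quadratic forms. We separate the singularities at the origin by setting
\[
\omega_0=\chi(\xi)|\xi|^a,\quad \omega_1=|\xi|^a-\omega_0,\quad L_j=\omega_j(D),\quad v=\nabla\omega_1,\quad \Phi_1=(1-\chi)\Phi_0 .
\]

\subsection{Symbols and norms}
Let $M=\jb x^b+\jb\xi^a$ and $\hbar=\jb x^{-1}\jb\xi^{-1}$. If $w$ is a product of powers of $\jb x$, $\jb\xi$ and $M$, then $S(w)$ denotes the class of symbols with
\[
|\partial_x^\alpha\partial_\xi^\beta e|\le C_{\alpha\beta}\,w\,\jb x^{-|\alpha|}\jb\xi^{-|\beta|},
\]
and $\Op(e)$ is the Weyl quantization. We use the following facts from \cite[\S\S18.5--18.6]{Ho}. Symbols in $S(1)$ give bounded operators on $L^2$. If $e_j\in S(w_j)$, then $\Op(e_1)\Op(e_2)$ has symbol $e_1e_2+\frac1{2i}\{e_1,e_2\}$ modulo $S(w_1w_2\hbar^2)$, and $i[\Op(e_1),\Op(e_2)]$ has symbol $\{e_1,e_2\}$ modulo $S(w_1w_2\hbar^3)$. A change of quantization alters a symbol in $S(w)$ by one in $S(w\hbar)$. All bounds depend on finitely many seminorms.

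For small $\ep>0$ let $W_\ep=M^{1-\ep}\jb x^{-b/2}\jb\xi^{-a/2}$ and
\[
\|f\|_{(\ep)}=\|\jb x^{\frac b2-b\ep}\jb D^{-\frac a2}f\|_2+\|\jb x^{-\frac b2}\jb D^{\frac a2-a\ep}f\|_2 .
\]
The two operators here are invertible, and $W_\ep$ is comparable to the sum of their weights. Splitting a symbol accordingly, we get
\begin{equation}\label{low}
\begin{aligned}
\|\Op(e)f\|_2&\lesssim\|f\|_{(\ep)}&&\text{for } e\in S(W_\ep),\\
|\inp{\Op(e)f}f|&\lesssim\|f\|_{(\ep)}^2&&\text{for } e\in S(W_\ep^2).
\end{aligned}
\end{equation}
The same holds with $M^{1/2}$ and $\|f\|_\Sigma$ in place of $W_\ep$ and $\|f\|_{(\ep)}$. Let $2\ep\le\min(\frac1a,\frac1b)$. One of $a,b$ is at most $2$, so $\jb x^{b/2-1}\jb\xi^{a/2-1}\le M^{1/2-2\ep}$. Thus
\begin{equation}\label{wts}
M^{\frac12}\hbar\le W_{2\ep}\le\jb x^{-b\ep}W_\ep,\qquad \jb x^{-b\ep}\le W_\ep\lesssim M^{\frac12-\ep}.
\end{equation}
We fix such an $\ep$, small enough for Lemma \ref{sing} below.

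The distance to the outgoing manifold $x=v(\xi)$ is measured by the vector valued symbol $z\in S(M^{1/2})$ and the norm $\|\cdot\|_*$ given by
\[
z=M^{\frac12-\frac1b}\,(x-v(\xi)),\qquad \|f\|_*=\|\Op(z)f\|_2+\|f\|_{(\ep)}\lesssim\|f\|_\Sigma .
\]
By \eqref{low} and \eqref{wts},
\begin{equation}\label{cz}
\|\Op(\mathbf c\cdot z)f\|_2\lesssim\|f\|_*\quad\text{for }\mathbf c\in S(1).
\end{equation}
Any $e\in S(M^{1/2})$ which is supported where $|z|\gtrsim M^{1/2}$ has this form, with $\mathbf c=ez/|z|^2$. The goal of this section is the following.

\begin{prop}\label{key}
There is a real function $\Phi\in S(\jb x^b)$ such that, for all $f\in\Sigma$,
\[
\cD_\Phi[f]\ge c\|f\|_*^2,\qquad c\|f\|_*^2-C\|f\|_2^2\le\cQ_\Phi[f],\qquad |\cQ_\Phi[f]|\le C\|f\|_*^2 .
\]
\end{prop}

The point is that the first inequality has no error term. The forms will be seen to be bounded on $\Sigma$, so we may take $f$ to be a Schwartz function.

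\subsection{Inequalities with error terms}
Let $\zeta=\chi(z/(c_0M^{1/2}))\in S(1)$ with $c_0$ small. On its support $|x-v|\ll 1+|x|+|v|$. Hence $\jb x^b\sim\jb\xi^a$ and $W_\ep\sim\jb x^{-b\ep}$ there.

\begin{lem}\label{absorb}
We have $\|f\|_\Sigma\lesssim\|f\|_*+\|f\|_{H^{a/2}}$. For every $\eta>0$,
\[
\|f\|_{(\ep)}\le\eta\|f\|_*+C_\eta\|\jb x^{-b\ep}f\|_2 .
\]
\end{lem}

\begin{proof}
The symbol $\zeta\jb x^{b/2}$ lies in $S(\jb\xi^{a/2})$, and \eqref{cz} applies to $(1-\zeta)\jb x^{b/2}$. This gives the first claim. Next let $e\in S(W_\ep)$ and $e'=(1-\zeta)(1-\chi(M/K))e$. By \eqref{wts}, $e'=\mathbf c\cdot z$ with $\mathbf c=O(K^{-\ep})$ in $S(1)$. Also $e-e'\in S(\jb x^{-b\ep})$. Therefore
\[
\|\Op(e)f\|_2\le CK^{-\ep}\|f\|_*+C_K\|\jb x^{-b\ep}f\|_2 .
\]
We apply this to the two operators which define $\|f\|_{(\ep)}$ and take $K$ large.
\end{proof}

The next lemma is where $b<n+2a$ is used.

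\begin{lem}\label{sing}
If $\ep$ is small and $\Psi(x)$ is a real function in $S(\jb x^{b+b\ep})$, then
\[
\inp{L_0f}f\lesssim\|f\|_{(2\ep)}^2,\qquad |\inp{[L_0,\Psi]f}f|\le C_\Psi\|f\|_{(2\ep)}^2,
\]
where $C_\Psi$ is a seminorm of $\Psi$ in this class.
\end{lem}

\begin{proof}
Let $g=\chi(D/4)f$ and $s=\frac b2-2b\ep\ge0$. Then $\|\jb x^sg\|_2\lesssim\|f\|_{(2\ep)}$ and $L_0f=L_0g$, which gives the first bound. For the second, write
\[
\inp{[L_0,\Psi]f}f=\inp{[L_0,\Psi]g}g+2i\im\inp{\chi(D)\Psi(1-\chi(D/4))f}{Lg}.
\]
The operator acting on $f$ in the last term has a Schwartz symbol, so this term is acceptable. It remains to show that $\jb x^{-s}[L_0,\Psi]\jb x^{-s}$ is bounded on $L^2$.

The kernel of $L_0$ is $O(\jb{x-y}^{-n-a})$. Where $\frac12\le\jb x/\jb y\le2$, the kernel of our operator is therefore $O(\jb{x-y}^{1-n-a}\jb x^{5b\ep-1})$, and Schur's test applies because $a>1$. Where $\jb x\ge2\jb y$, it is $O(\jb x^{\frac b2+3b\ep-n-a}\jb y^{-s})$. The integral in $y$ of its square is at most
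\[
C\jb x^{b+6b\ep-2n-2a}\,\jb x^{\max(0,\,n-b+4b\ep)}\log(2+|x|).
\]
This is integrable for small $\ep$, since $\max(b,n)<n+2a$. The remaining region is symmetric.
\end{proof}

For $\Psi\in S(\jb x^b)$ let
\[
B_\Psi=(a-1)\omega_1+\tfrac1a\,x\cdot\nabla\Psi-v\cdot\nabla\Psi .
\]
Young's inequality gives $\jb\xi^{a-1}\jb x^{b-1}\le M$. Hence $B_\Psi\in S(M)$ and
\begin{equation}\label{split}
\cD_\Psi=\Op(B_\Psi+r_\Psi)+\big((a-1)L_0-i[L_0,\Psi]\big),\qquad r_\Psi\in S(M\hbar^2),
\end{equation}
where $r_\Psi$ is linear in $\Psi$. In particular $\cD_\Psi$ is bounded on $\Sigma$. So is $\cQ_\Psi$, since $x\cdot\xi\in S(M)$.

\begin{lem}\label{gard}
Each of $\cD_{\Phi_1}[f]$ and $\cQ_{\Phi_1}[f]$ is $O(\|f\|_*^2)$, and each is bounded below by $c\|f\|_*^2-C\|\jb x^{-b\ep}f\|_2^2$.
\end{lem}

\begin{proof}
By \eqref{split} and Lemma \ref{sing}, up to $O(\|f\|_{(\ep)}^2)$ these are the forms of $\Op(B)$, where $B=B_{\Phi_1}$ and $B=\omega_1-x\cdot\xi+\Phi_1$, respectively. For $|x|,|\xi|\ge2$ we have $\nabla\Phi_0(v)=\xi$ and $\Phi_0(v)=(a-1)|\xi|^a$. There the two symbols equal
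\begin{equation}\label{breg}
\begin{aligned}
&\Phi_0(v)-\Phi_0(x)-\nabla\Phi_0(x)\cdot(v-x),\\
&\Phi_0(x)-\Phi_0(v)-\nabla\Phi_0(v)\cdot(x-v).
\end{aligned}
\end{equation}

We claim that, for large $M$, $B=z\cdot\Gamma z$ with a real symmetric, uniformly positive definite matrix $\Gamma\in S(1)$. On the support of $\zeta$ this is Taylor's formula, because the Hessian of $\Phi_0$ is comparable to $M^{1-2/b}I$ on the segment from $x$ to $v$. Next consider the functions \eqref{breg} on all of $\R^{2n}$, with $v=\nabla|\xi|^a$. They are continuous and homogeneous of degree one under $(x,\xi)\mapsto(\lambda^{1/b}x,\lambda^{1/a}\xi)$. By strict convexity they are positive for $x\ne v$, and they differ from $B$ by $o(M)$. So on the support of $1-\zeta$ we have $B\sim M\sim|z|^2$ for large $M$, and we may take $\Gamma=B|z|^{-2}I$. Combining the two choices with the weights $\zeta$ and $1-\zeta$ proves the claim. We extend $\Gamma$ to bounded $M$ as a smooth positive definite matrix.

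The real symbol $\tilde z=\Gamma^{1/2}z$ satisfies $B=|\tilde z|^2$ outside a compact set. Since $\{\tilde z_j,\tilde z_j\}=0$,
\[
\inp{\Op(B)f}f=\|\Op(\tilde z)f\|_2^2+O(\|f\|_{(\ep)}^2).
\]
Since $\Gamma^{\pm1/2}\in S(1)$, we also have $\|\Op(\tilde z)f\|_2+\|f\|_{(\ep)}\sim\|f\|_*$. Lemma \ref{absorb} finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
We first find a weight which gives positivity but has the wrong size at infinity. The uncertainty principle and scaling give $\|f\|_2^2\le\eta\||x|^{b/2}f\|_2^2+C_\eta\inp{Lf}f$ for every $\eta>0$. With Lemmas \ref{absorb} and \ref{gard} this shows that $\cD_{\Phi_1}[f]+C\inp{Lf}f\gtrsim\|f\|_\Sigma^2$. Since $\cD_{\vartheta\Phi_1}=\vartheta\cD_{\Phi_1}+(1-\vartheta)(a-1)L$, we can fix $\vartheta\in(0,1)$ such that
\begin{equation}\label{ell}
\cD_{\vartheta\Phi_1}[f]\ge c\|f\|_\Sigma^2 .
\end{equation}

We now pass from $\vartheta\Phi_1$ to $\Phi_1$ at a large radius $R$. Take smooth radial functions $\zeta_1\ge0$ and $\zeta_2>0$ with $\zeta_1^2+\zeta_2^2=1$, such that $\zeta_1=0$ for $|x|\le1$ and $\zeta_2=|x|^{-b/2-b\ep}$ for $|x|\ge2$. Set $\chi_j=\zeta_j(\cdot/R)$. Define the radial function $\Psi$ by $\Psi(0)=0$ and $\nabla\Psi=\chi_1^2\nabla\Phi_1$, and let
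\[
\Phi=\vartheta\Phi_1+(1-\vartheta)\Psi+C_R .
\]
Since $\nabla(\Phi-\Phi_1)=-(1-\vartheta)\chi_2^2\nabla\Phi_1$, we can choose the constant $C_R$ so that $\Phi-\Phi_1=O_R(\jb x^{-2b\ep})$. For any fixed $R$, the assertions about $\cQ_\Phi$ then follow from Lemma \ref{gard}.

We claim that, with a constant independent of $R$,
\begin{equation}\label{ims}
\big|\cD_\Phi[f]-\cD_{\Phi_1}[\chi_1f]-\cD_{\vartheta\Phi_1}[\chi_2f]\big|\le CR^{-b\ep}\|f\|_{(\ep)}^2 .
\end{equation}
The operator in question is
\[
(\cD_\Phi-\cD_{\vartheta\Phi_1})-\chi_1\cD_{\Phi_1}\chi_1-(\chi_2\cD_{\vartheta\Phi_1}\chi_2-\cD_{\vartheta\Phi_1}).
\]
After we write $\chi_2=1-(1-\chi_2)$, every term contains a factor $\Psi$, $\chi_1$ or $1-\chi_2$. These vanish for $|x|\le R$. So the first is $O(R^{-b\ep})$ in $S(\jb x^{b+b\ep})$, and the other two are $O(R^{-b\ep})$ in $S(\jb x^{b\ep})$. By \eqref{wts},
\[
\|\chi_1f\|_{(2\ep)}+\|(1-\chi_2)f\|_{(2\ep)}\lesssim R^{-b\ep}\|f\|_{(\ep)} .
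\]
Thus Lemma \ref{sing} and polarization take care of all terms coming from $L_0$ in \eqref{split}. Among the other terms the principal symbols cancel, because
\[
B_\Phi=\chi_1^2B_{\Phi_1}+\chi_2^2B_{\vartheta\Phi_1}.
\]
The Poisson brackets in the symmetric products $\chi_j\Op(\cdot)\chi_j$ cancel as well. What remains is $O(R^{-b\ep})$ in $S(M\hbar^2\jb x^{b\ep})\subset S(W_\ep^2)$. This proves \eqref{ims}.

By \eqref{ims}, \eqref{ell} and Lemma \ref{gard},
\[
\cD_\Phi[f]\ge c\|\chi_1f\|_*^2+c\|\chi_2f\|_\Sigma^2-C\|\jb x^{-b\ep}\chi_1f\|_2^2-CR^{-b\ep}\|f\|_*^2 .
\]
By our choice of $\zeta_2$ we have $\jb x^{-b\ep}\chi_1\lesssim R^{-b/2}\jb x^{b/2}\chi_2$. So for large $R$ the third term is absorbed by the second. Finally $1-\chi_1=\frac{\chi_2}{1+\chi_1}\,\chi_2$, which gives $\|f\|_*\lesssim\|\chi_1f\|_*+\|\chi_2f\|_\Sigma$ uniformly in $R$. Taking $R$ large completes the proof. \qed

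\section{Estimates by localization in space and frequency}\label{sec3}

\subsection{Approximation by decaying free waves}
We keep the notation of Section \ref{sec2}. Let $\beta\in C_c^\infty(\R^n\setminus\{0\})$ and $t\ge1$. By stationary phase, the convolution kernel of $U(t)\beta(D)$ is
\begin{equation}\label{stat}
t^{-\frac n2}e^{it\Phi_0(x/t)}\alpha_t(x/t)+O_k\big((t+|x|)^{-k}\big)
\end{equation}
for every $k$. Here $\alpha_t$ is supported in a fixed annulus and is bounded, with all its derivatives, uniformly in $t$.

\begin{lem}\label{approx}
There is a bounded operator $T$ on $L^2$ such that
\[
\|U(-1)f-Tf\|_2\lesssim\|f\|_*,\qquad \|U(\tau)Tf\|_p\lesssim\tau^{-n(\frac12-\frac1p)}\|f\|_p
\]
for $\tau\ge1$ and $2\le p<\infty$.
\end{lem}

\begin{proof}
For a large constant $N_0$ set
\[
Tf=\sum_{N\ge N_0}\widetilde P_N\,\chi(N^{1-\frac a2}x)\,U(-1)P_Nf .
\]
This is bounded on $L^2$ by almost orthogonality.

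Let $\gamma_N=\chi(x/(CN^{a-1}))$ with $C$ large. We have $|1-\chi(y)|\le|y|$ and $xU(-1)P_N=U(-1)(x-v(D))P_N$. So $\|U(-1)f-Tf\|_2^2$ is bounded by a constant times
\[
\|\chi(2D/N_0)f\|_2^2+\sum_{N\ge N_0}\Big(\|P_N(1-\gamma_N)f\|_2^2+N^{2-a}\|(x-v(D))P_N\gamma_Nf\|_2^2\Big).
\]
The first term is $O(\|f\|_{(\ep)}^2)$. For the sum we average over random signs. It is then enough to estimate the operators
\[
\sum\pm P_N(1-\gamma_N),\qquad (x-v(D))\sum\pm N^{1-\frac a2}P_N\gamma_N
\]
uniformly in the signs. The principal symbol of the first is in $S(1)$ and is supported where $|z|\sim M^{1/2}$. In the second, $M\sim N^a$ on the support of the $N$-th term, so the sum has its symbol in $S(M^{1/2-1/b})$. Thus each operator has a symbol of the form $\mathbf c\cdot z$ modulo $S(M^{1/2}\hbar)$, and \eqref{cz} gives the first estimate.

For the second estimate we interpolate between $L^2$ and $L^\infty$. It suffices to show that the kernels $K_N$ of the terms of $U(\tau)T$ satisfy
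\begin{equation}\label{KN}
\sup_x\sum_N\int|K_N(x,y)|\,dy\lesssim\tau^{-n/2}.
\end{equation}
Let $\lambda=N^a$. After a dilation by $N$, the $N$-th term becomes
\[
U(\tau\lambda)\widetilde P_1\,\chi(\lambda^{-1/2}x)\,U(-\lambda)P_1 .
\]
We insert \eqref{stat} twice. The error terms contribute $O(\tau^{-n/2}\lambda^{-1})$ to \eqref{KN}. The main term is supported where $|x|\sim\tau\lambda$ and $|y|\sim\lambda$. Writing the intermediate variable as $\lambda^{1/2}w$, we see that its modulus is
\[
(\tau\lambda)^{-\frac n2}\Big|\int e^{-i\lambda^{1/2}w\cdot(\nabla\Phi_0(x/\tau\lambda)-\nabla\Phi_0(y/\lambda))}\,\alpha(w)\chi(w)\,dw\Big|.
\]
Here $\alpha$ includes the quadratic Taylor remainders of the phases, and it has uniformly bounded derivatives. The map $\nabla\Phi_0$ is bi-Lipschitz on annuli. So this is $O((\tau\lambda)^{-n/2}\jb{\lambda^{-1/2}(y-x/\tau)}^{-n-1})$, and its integral in $y$ is $O(\tau^{-n/2})$. In the original variables the main term is supported in $|x|\sim\tau N^{a-1}$. These sets overlap boundedly, and \eqref{KN} follows.
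\end{proof}

\subsection{Incoming and outgoing radial waves}
For the rest of this section $n\ge2$ and $\frac{2n}{2n-1}<a<2$. Set
\[
r=\frac{2n}{n-a},\qquad \sigma=\frac{2n-1}2\Big(\frac12-\frac1r\Big)-\frac12\in\Big(0,\frac12\Big).
\]
The positivity of $\sigma$ means that $L^2_tL^r_x$ lies strictly inside the range of \cite{CL}. Let $E_1=\{|x|<2\}$, and let $E_\lambda=\{\lambda\le|x|<2\lambda\}$ for dyadic $\lambda\ge2$. A \emph{half wave} of sign $\epsilon=\pm1$ is an operator
\[
\cT h(t,x)=\int e^{i\epsilon\rho|x|-it\rho^a}\alpha(|x|,\rho)h(\rho)\,d\rho,
\]
where $\alpha$ is supported in $\frac14\le\rho\le4$ and $|\partial_\rho^k\alpha|\le C_k\jb x^{-(n-1)/2}$. The first estimate below is essentially the one in \cite[Proposition 3.1]{CL}.

\begin{lem}\label{half}
Let $\cT_1,\cT_2$ be half waves of signs $\epsilon_1,\epsilon_2$. Then
\[
\|\cT_1h\|_{L^2_tL^r(E_\lambda)}\lesssim\lambda^{-\sigma}\|h\|_2 .
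\]
Let $K(t-s,x,y)$ be the kernel of $\cT_1\cT_2^*$. Its restriction to $\epsilon_1(t-s)<0$ defines an operator from $L^2_tL^{r'}(E_{\lambda'})$ to $L^2_tL^r(E_\lambda)$ of norm at most $C\min(1,\lambda'/\lambda)(\lambda\lambda')^{-\sigma}$.
\end{lem}

\begin{proof}
The phase of $K(t,x,y)$ is $(\epsilon_1|x|-\epsilon_2|y|)\rho-t\rho^a$.

First let $\frac12\le\lambda/\lambda'\le2$. Expanding $\alpha$ in a Fourier series in $\rho$ and using Plancherel's theorem, we get $\|\cT_jh(t)\|_{L^2(\R^n)}\lesssim\|h\|_2$. Van der Corput's lemma gives $|K|\lesssim\lambda^{1-n}\jb t^{-1/2}$ on $E_\lambda\times E_{\lambda'}$. By interpolation, $K(t)$ maps $L^{r'}(E_{\lambda'})$ to $L^r(E_\lambda)$ with norm $O((\lambda^{1-n}\jb t^{-1/2})^{a/n})$. For $|t|\ge C\lambda$ the phase is nonstationary and the norm is $O(|t|^{-2})$. So its integral in $t$ is $O(\lambda^{-2\sigma})$. Young's inequality gives the second assertion in this case. It also gives the same bound without the restriction on $t-s$, and hence the first assertion.

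If $\lambda\ge4\lambda'$ and $\epsilon_1t<0$, the derivative of the phase has size at least $c(\lambda+|t|)$. So $K=O_k((\lambda+|t|)^{-k})$, which suffices.

If $\lambda'\ge4\lambda$, then in the same way $K=O_k((\lambda'+|t|)^{-k})$ for $\epsilon_2t>0$. Up to a negligible error, the restricted operator is therefore either $0$ or $\cT_1\cT_2^*$. The first assertion applies to both factors.
\end{proof}

\begin{lem}\label{unit}
Let $I=[t_0,t_1]$, and let $\beta$ be smooth and supported in $[\frac12,2]$. Suppose that $w$ and $G$ are radial, $\widehat w$ is supported in $\frac12\le|\xi|\le2$, and $iw_t-Lw=\beta(|D|)G$ on $I$. Then for $\lambda\ge1$ the norms of $w$ and $\nabla w$ in $L^2(I;L^r(E_\lambda))$ are at most
\begin{equation}\label{unitb}
C\lambda^{-\sigma}\Big(\|w(t_0)\|_2+\|w(t_1)\|_2+\sum_{\lambda'\ge1}\min\Big(1,\frac{\lambda'}\lambda\Big)\lambda'^{-\sigma}\|G\|_{L^2(I;L^{r'}(E_{\lambda'}))}\Big).
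\end{equation}
For $\lambda=1$ we may replace $L^r$ by $L^\infty$.
\end{lem}

\begin{proof}
The Fourier transform of the surface measure on $S^{n-1}$ equals $\sum_\pm e^{\pm i|x|}\alpha_\pm(|x|)$, where $\alpha_\pm$ are symbols of order $-\frac{n-1}2$ on $[0,\infty)$ (see \cite[Ch.~VIII]{St}). Put $h_t(\rho)=\rho^{n-1}e^{it\rho^a}\widehat w(t,\rho)$, so that $\|h_t\|_2\sim\|w(t)\|_2$. Then $w(t)=(\cT_+h_t+\cT_-h_t)(t)$, with half waves $\cT_\pm$ of sign $\pm1$. By Duhamel's formula, $h_t-h_{t'}=\mathcal R^*(1_{(t',t)}G)$ for $t'<t$, where $\mathcal R$ is a sum of two half waves. Hence
\[
w(t)=\big(\cT_-h_{t_0}+\cT_+h_{t_1}+\cT_-\mathcal R^*(1_{(t_0,t)}G)-\cT_+\mathcal R^*(1_{(t,t_1)}G)\big)(t).
\]
Lemma \ref{half} now gives the bound for $w$. The other bounds follow, because $w$ and $\nabla w$ are convolutions of $w$ with Schwartz functions, and \eqref{unitb} changes by a factor at most $4$ when $\lambda$ is doubled.
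\end{proof}

\subsection{Regularity under dilations}
Let $f^\theta=e^{i\theta A}f=e^{n\theta/2}f(e^\theta\cdot)$ and
\[
\|f\|_X^2=\sum_{R\in2^{\mathbb Z}}\|f\|_{L^r(R\le|x|<2R)}^2 .
\]
The dual space $X'$ is defined in the same way with $r'$. Dilations with $|\theta|\le1$ are uniformly bounded on $X$ and $X'$. So are the operators $\chi(D/K)$, by Schur's test on the shells, since their kernels are bounded in $L^1$ and are $O(|x|^{-n})$. For functions on $I\times\R^n$ and $0<\theta\le1$ we set
\[
\Omega(u,\theta)=\theta\|u\|_{L^2X}+\sup_{|\theta'|\le\theta}\|u^{\theta'}-u\|_{L^2X}.
\]
We define $\Omega'(G,\theta)$ in the same way with $X'$.

\begin{prop}\label{dil}
Let $I$ be a compact interval. Let $u\in C(I;L^2)$ be a radial solution of $iu_t-Lu=G$ with $\|u(t)\|_2\le m$. Assume that $G$ belongs to $L^2(I;X')$, and to $L^1(I;L^s)$ for some $s\in[1,2]$. Then, with a constant independent of $I$,
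\[
\Omega(u,\theta)\lesssim\theta^\sigma m+\sum_{\lambda\ge1}\min(1,\theta\lambda)\,\lambda^{-\sigma}\,\Omega'(G,1/\lambda),\qquad 0<\theta\le1 .
\]
In particular $\Omega(u,\theta)\lesssim\theta^\sigma(m+\|G\|_{L^2X'})$.
\end{prop}

\begin{proof}
Choose a radial $\phi\in C_c^\infty(|x|<\frac14)$ with $\int\phi=0$ and $\widehat\phi\ne0$ on $\frac12\le|\xi|\le2$. Let $\phi_N=N^n\phi(N\cdot)$. We first show that, for dyadic $\lambda\ge1$,
\begin{equation}\label{src}
\sum_N\|\phi_N*G\|^2_{L^2L^{r'}(N^{-1}E_\lambda)}\lesssim\Omega'(G,1/\lambda)^2 .
\end{equation}
Let $\lambda\ge2$ and $Ny\in E_\lambda$. Since $G$ is radial and $\int\phi=0$, polar coordinates give
\[
|\phi_N*G(y)|\lesssim\lambda\int_{|\theta|\le1/\lambda}|G(e^\theta y)-G(y)|\,d\theta .
\]
This implies \eqref{src}. For $\lambda=1$ we use instead
\[
\|\phi_N*G\|_{L^{r'}(|y|<2/N)}\lesssim\sum_{R\le2/N}(NR)^{n/r}\|G\|_{L^{r'}(R\le|y|<2R)},
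\]
which follows from Young's and H\"older's inequalities.

For $\lambda\in2^{\mathbb Z}$ let
\[
w_\lambda=\sum_N1_{\{\lambda\le N|x|<2\lambda\}}\big(|P_Nu|+N^{-1}|\nabla P_Nu|\big).
\]
We have $P_NG=\beta(|D|/N)(\phi_N*G)$ for a fixed $\beta$. The norms $L^2_tL^r_x$ for the solution and $L^2_tL^{r'}_x$ for the forcing term are invariant under the $L^2$ scaling. So we can apply Lemma \ref{unit} to each $P_Nu$ and sum in $\ell^2$. By \eqref{src}, for $\lambda\ge1$,
\[
\|w_\lambda\|_{L^2X}\lesssim\Xi(\lambda):=\lambda^{-\sigma}\Big(m+\sum_{\lambda'\ge1}\min\Big(1,\frac{\lambda'}\lambda\Big)\lambda'^{-\sigma}\Omega'(G,1/\lambda')\Big).
\]
For $\lambda<1$, the $L^\infty$ bound in that lemma gives $\|w_\lambda\|_{L^2X}\lesssim\lambda^{n/r}\Xi(1)$.

Clearly $|u|\le\sum w_\lambda$. Let $|\theta'|\le\theta$. Using the fundamental theorem of calculus for the frequencies with $N|x|\le1/\theta$, we get
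\[
|u(e^{\theta'}x)-u(x)|\lesssim\sum_{\lambda\le C/\theta}\lambda\int_{-\theta}^\theta w_\lambda(e^\tau x)\,d\tau+\sum_{\lambda\ge c/\theta}\big(w_\lambda(x)+w_\lambda(e^{\theta'}x)\big).
\]
Thus $\Omega(u,\theta)\lesssim\sum_{\lambda\ge1}\min(1,\theta\lambda)\Xi(\lambda)$. The proposition follows, since $0<\sigma<1$ and $\min(1,\theta\lambda)\min(1,\lambda'/\lambda)\le\min(1,\theta\lambda')$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec4}

\subsection{The condition $\kappa>2/n$}\label{nec}
We first check that the argument of \cite{Str,Ba} works for every $a>1$. Let $0<\kappa\le\min(1,2/n)$, and suppose that a solution in the class of Theorem \ref{thm1} scatters.

By stationary phase, the unitary operators
\[
\mathcal W_tg(y)=t^{n/2}e^{-it\Phi_0(y)}U(t)g(ty)
\]
converge strongly to a unitary operator $\mathcal W$ as $t\to\infty$. If $\widehat\psi\in C_c^\infty(\R^n\setminus\{0\})$, then $\mathcal W_t\psi$ also converges uniformly. The limits $\mathcal W\psi$ fill out $C_c^\infty(\R^n\setminus\{0\})$. Since $F:L^2\to L^{2/(1+\kappa)}$ is continuous,
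\[
i\,t^{\frac{n\kappa}2}\frac d{dt}\inp{U(-t)u}\psi=\inp{F(\mathcal W_tU(-t)u)}{\mathcal W_t\psi}\longrightarrow\inp{F(\mathcal W\varphi_+)}{\mathcal W\psi}.
\]
But $\inp{U(-t)u}\psi$ is bounded and $n\kappa/2\le1$, so the limit vanishes for all such $\psi$. Hence $\varphi_+=0$, and $u=0$ by conservation of mass.

\subsection{The monotonicity formula}
We turn to Theorem \ref{thm1}. By translation and reversal of time, we may prescribe $u(1)=\varphi$ and work on $[1,\infty)$. We regularize the nonlinearity at a length proportional to $t$. This choice leaves the monotonicity intact.

Let $\mathfrak g_\ell=\ell^{-n}\mathfrak g(\cdot/\ell)$, where $\mathfrak g$ is the Gaussian probability density. For $0<\nu<1$ set
\[
G(s)=\frac2p\,\frac{s^{p/2+1}}{s+\nu},\qquad \varrho=\mathfrak g_{\nu t}*|u|^2,\qquad \mathcal P(t,u)=\int G(\varrho)\,dx,
\]
and $V=\mathfrak g_{\nu t}*G'(\varrho)$. The function $G$ is convex, $G'$ is locally Lipschitz, and
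\begin{equation}\label{Gs}
sG'(s)\ge\tfrac p2G(s),\qquad G'(s)\lesssim s^{\kappa/2},\qquad s^{p/2}\le pG(s)+\nu^{\kappa/2}s .
\end{equation}
Take $\varphi_\nu\in C_c^\infty$ with $\varphi_\nu\to\varphi$ in $\Sigma\cap L^p$, and consider
\begin{equation}\label{reg}
iu_t=Lu+Vu,\qquad u(1)=\varphi_\nu .
\end{equation}

The group $U(t)$ is strongly continuous on $\Sigma$. Indeed, for $e^{-itL_1}$ this follows from Gronwall's inequality, because $i[L_1,\jb x^b]$ has its symbol in $S(M)$. The operator $L_0$ is bounded on $\Sigma$, because $\omega_0\in H^s$ for all $s<\frac n2+a$, so that $\omega_0$ multiplies $H^{b/2}$.

The potential $V$ is real. For each $k$, the map $u\mapsto V$ is bounded and Lipschitz from bounded subsets of $L^2$ into $W^{k,\infty}$. So \eqref{reg} has a global solution $u=u_\nu$ of constant mass, which is continuous in $\Sigma$ and in every $H^k$.

Let $\Phi$ be given by Proposition \ref{key}, and let $f_t(x)=t^{\frac n{2a}}u(t,t^{\frac1a}x)$. Define $H=\inp{Lu}u+\mathcal P$ and
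\[
\cC(t)=tH-\inp{Au}u+\int\Phi(t^{-1/a}x)|u|^2dx=\cQ_\Phi[f_t]+t\,\mathcal P .
\]

\begin{prop}\label{mono}
The function $H$ is nonincreasing, and
\begin{equation}\label{mono1}
\frac{d\cC}{dt}\le-\frac1t\,\cD_\Phi[f_t]-\Big(\frac{n\kappa}2-1\Big)\mathcal P .
\end{equation}
Consequently there is $c>0$ such that, uniformly in $\nu$ and $t\ge1$,
\begin{equation}\label{mono2}
\int_t^\infty\Big(\frac{\|f_\tau\|_*^2}\tau+\mathcal P\Big)d\tau\lesssim t^{-c}\big(\|\varphi_\nu\|_\Sigma^2+\|\varphi_\nu\|_p^p\big).
\end{equation}
\end{prop}

\begin{proof}
Let $\partial_t\mathcal P$ denote the derivative at fixed $u$. Then $H'=\partial_t\mathcal P$. This is nonpositive by Jensen's inequality and the semigroup property of Gaussians. We also have
\begin{align*}
\frac d{dt}\inp{Au}u&=a\inp{Lu}u-\int x\cdot\nabla V\,|u|^2dx,\\
\frac d{dt}\int\Phi(t^{-1/a}x)|u|^2dx&=\frac1t\Big\langle\Big(i[L,\Phi]-\frac1a\,x\cdot\nabla\Phi\Big)f_t,f_t\Big\rangle .
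\end{align*}
These identities are justified by truncating $x$ and $\Phi$ smoothly at a large radius. The resulting forms are bounded on $\Sigma$ uniformly in the radius, and they converge on Schwartz functions.

The term $-\int x\cdot\nabla V|u|^2$ is the derivative at $\lambda=1$ of
\[
\mathcal P\big(t,\lambda^{n/2}u(\lambda\cdot)\big)=\lambda^{-n}\int G\big(\lambda^n\,\mathfrak g_{\lambda\nu t}*|u|^2\big)dx .
\]
By \eqref{Gs}, it therefore equals
\[
n\int\big(\varrho G'(\varrho)-G(\varrho)\big)dx+t\,\partial_t\mathcal P\ \ge\ \frac{n\kappa}2\mathcal P+t\,\partial_t\mathcal P .
\]
In $\cC'$ the two terms $t\,\partial_t\mathcal P$ cancel, and we obtain \eqref{mono1}.

By Proposition \ref{key} and $\kappa>2/n$,
\begin{equation}\label{ode}
t\,\cC'\le-c_1\big(\|f_t\|_*^2+t\,\mathcal P\big)\le-c|\cC|,\qquad \cC\ge-C\|\varphi_\nu\|_2^2 .
\end{equation}
If $\cC$ were ever negative, the first inequality would force it to tend to $-\infty$, contradicting the second. So $0\le\cC(t)\le t^{-c}\,\cC(1)$. Integrating \eqref{ode} gives \eqref{mono2}, since $\cC(1)\lesssim\|\varphi_\nu\|_\Sigma^2+\|\varphi_\nu\|_p^p$.
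\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\subsubsection{Existence}
We let $\nu\to0$. The bound on $H$ and \eqref{Gs} show that $u_\nu$ is bounded in $L^\infty_tH^{a/2}$ and $\varrho$ is bounded in $L^\infty_tL^{p/2}$. The bound on $\cC$, Proposition \ref{key} and Lemma \ref{absorb} show that $u_\nu$ is bounded in $\Sigma$ on compact time intervals. By the Cauchy--Schwarz and H\"older inequalities,
\[
\int V|u_\nu||h|\,dx\lesssim\int\varrho^{\frac{\kappa+1}2}\big(\mathfrak g_{\nu t}*|h|^2\big)^{\frac12}dx\le C\|h\|_p .
\]
So $Vu_\nu$ is bounded in $L^\infty_tL^{p'}$, and $\partial_tu_\nu$ is bounded in a Sobolev space of negative order.

The embedding $\Sigma\subset L^2$ is compact. Hence, along a subsequence, $u_\nu\to u$ in $L^2$, locally uniformly in $t$. For each $t$ we then have $\varrho\to|u|^2$ in $L^1$. Thus $G'(\varrho)$, which is bounded in $L^{p/\kappa}$, tends to $|u|^\kappa$ in $L^1_{loc}$, and so does $V$. It follows that $Vu_\nu\to F(u)$ locally in measure, and therefore weakly in $L^{p'}$. So $u$ is a solution in the stated class, and it has constant mass. It can be taken radial if $\varphi$ is.

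Define $f_t$ from $u$ as before, and let $d(t)=\|U(-1)f_t-Tf_t\|_2$. This expression is continuous with respect to $u(t)\in L^2$. By Lemma \ref{approx}, \eqref{mono2} and Fatou's lemma,
\begin{equation}\label{tail}
\int_t^\infty\Big(\frac{d(\tau)^2}\tau+\|u(\tau)\|_p^p\Big)d\tau\lesssim t^{-c}\big(\|\varphi\|_\Sigma^2+\|\varphi\|_p^p\big).
\end{equation}
In particular \eqref{Lp} holds.

\subsubsection{Scattering}
Constants may now depend on $\varphi$. Let $g(t)=U(-t)u(t)$ and $\psi_t(x)=t^{-\frac n{2a}}(Tf_t)(t^{-\frac1a}x)$. By scaling, $\|g(t)-\psi_t\|_2=d(t)$. Since $n\kappa/2>1$, Lemma \ref{approx} also gives
\[
\int_t^\infty\|U(\tau)\psi_t\|_p^p\,d\tau\lesssim\|u(t)\|_p^p\int_t^\infty(t/\tau)^{n\kappa/2}d\tau\lesssim t\|u(t)\|_p^p .
\]
Let $s\ge t$. Testing the equation with $\chi(D/K)U(\tau)\psi_t$ and letting $K\to\infty$, we get
\[
\inp{g(s)-g(t)}{\psi_t}=-i\int_t^s\inp{F(u(\tau))}{U(\tau)\psi_t}\,d\tau .
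\]
The mass is conserved, so H\"older's inequality yields
\begin{align*}
\|g(s)-g(t)\|_2^2&=2\re\inp{g(t)-g(s)}{g(t)}\\
&\lesssim d(t)+\Big(\int_t^\infty\|u\|_p^p\,d\tau\Big)^{1/p'}\big(t\|u(t)\|_p^p\big)^{1/p}.
\end{align*}
By \eqref{tail}, each interval $[t_0,2t_0]$ contains a time $t$ with $d(t)^2+t\|u(t)\|_p^p\lesssim t_0^{-c}$. Hence $\|g(s)-g(s')\|_2\lesssim t_0^{-c/4}$ for all $s,s'\ge2t_0$. This proves scattering, with $\delta=c/4$.

\subsubsection{Uniqueness}
If $n=1$, then $H^{a/2}\subset L^\infty$ and Gronwall's inequality in $L^2$ applies. Otherwise, $\kappa(n-a)<2a$ means that the exponent $q$ with $\frac aq+\frac np=\frac n2$ is larger than $2$. By \eqref{str} and the Christ--Kiselev lemma \cite{CK}, two solutions in $L^\infty_tL^p$ which agree at one point of an interval $I$ satisfy
\[
\|u-\tilde u\|_{L^q(I;L^p)}\lesssim\|F(u)-F(\tilde u)\|_{L^{q'}(I;L^{p'})}\le C|I|^{1-2/q}\|u-\tilde u\|_{L^q(I;L^p)} .
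\]
So they coincide. This completes the proof of Theorem \ref{thm1}. \qed

\subsection{Proof of Theorem \ref{thm2}}
The H\"older and Hardy--Littlewood--Sobolev inequalities give
\[
\|F(f)-F(g)\|_{p'}\lesssim(\|f\|_p+\|g\|_p)^{q-2}\|f-g\|_p .
\]
Together with \eqref{str} and \cite{CK}, this gives the standard local theory by contraction in $L^q_tL^p_x$ (cf.\ \cite{GW,CHKL}). There is a unique maximal radial solution $u\in C(J;L^2)\cap L^q_{loc}(J;L^p)$, and its mass is conserved. If $u\in L^q(J;L^p)$, then $J=\R$ and $u$ scatters.

Fix a compact interval $I\subset J$ and put
\[
\cI=\int_IP(u)\,dt<\infty,\qquad Y=\|F(u)\|_{L^2(I;X')} .
\]
Proposition \ref{dil} with $G=0$ shows that $\|U(t)f\|_{L^2X}\lesssim\|f\|_2$ for radial $f$. By duality, \eqref{str} and the Christ--Kiselev lemma,
\begin{equation}\label{fin}
\|u\|_{L^q(I;L^p)}\lesssim m+Y .
\end{equation}
We shall bound $Y$ in terms of $\cI$, and $\cI$ independently of $I$.

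\subsubsection{Estimates for the nonlinearity}
For radial $f,g$ with $L^2$ norms at most $m$ we claim that
\begin{equation}\label{nl}
\|F(f)\|_{X'}^2\lesssim m^{q-2}P(f),\qquad \|F(f)-F(g)\|_{X'}\lesssim m^{q-2}\|f-g\|_X .
\end{equation}
Write $F(f)=V_ff$. The norm of $V_f$ in $L^{n/a}$ of any dyadic shell is $O(m^{q-2})$. This is clear for the power. In the Hartree case we may assume by scaling that $1\le|x|<2$. The mean of $|x-y|^{-a}$ over $|y|=\rho$ is bounded if $n\ge3$, and it is $O(1+||x|-\rho|^{1-a})$ if $n=2$. Since $a<2$, it is bounded in $L^{n/a}(1\le|x|<2)$ uniformly in $\rho$, and Minkowski's inequality applies.

By H\"older's inequality on each shell, $\int V_f|h|^2\lesssim m^{q-2}\|h\|_X^2$. Now \eqref{nl} follows by duality and the Cauchy--Schwarz inequality. For the Hartree difference we also use
\[
\iint\frac{|fh_1|(x)\,|fh_2|(y)}{|x-y|^a}\,dx\,dy\le\Big(\int V_f|h_1|^2\Big)^{\frac12}\Big(\int V_f|h_2|^2\Big)^{\frac12}.
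\]

In particular $Y^2\lesssim m^{q-2}\cI$. Mass-criticality means that
\[
F(f^\theta)=e^{a\theta}F(f)^\theta,\qquad P(f^\theta)=e^{a\theta}P(f).
\]
So \eqref{nl} also gives
\begin{equation}\label{mod}
\Omega'(F(u),\theta)\lesssim\min\big(Y,\ \theta Y+m^{q-2}\Omega(u,\theta)\big).
\end{equation}

\subsubsection{Dilation regularity of the solution}
Let $\Lambda=C_0(1+m)^{(q-2)/\sigma}$ with $C_0$ large. We show that
\begin{equation}\label{regu}
\Omega(u,\theta)\lesssim\theta^\sigma m+\theta\Lambda^{1-\sigma}Y=:\Theta(\theta),\qquad 0<\theta\le1 .
\end{equation}
We may assume $m>0$. Then $K=\sup_\theta\Omega(u,\theta)/\Theta(\theta)$ is finite by Proposition \ref{dil}. In that proposition we use the first bound of \eqref{mod} for $\lambda\le\Lambda$, and the second for $\lambda>\Lambda$. Since $\min(1,\theta\lambda)\Theta(1/\lambda)\le\Theta(\theta)$, we obtain
\[
\Omega(u,\theta)\lesssim\Theta(\theta)+Km^{q-2}\sum_{\lambda>\Lambda}\lambda^{-\sigma}\,\Theta(\theta).
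\]
Thus $K\le C+CC_0^{-\sigma}K$, and \eqref{regu} follows once $C_0$ is fixed large enough.

By \eqref{nl} and Taylor's formula,
\[
P(g)-P(f)=\re\inp{F(f)}{g-f}+O(m^{q-2}\|g-f\|_X^2).
\]
We take $f=u$ and $g=u^\theta$, and note that $m^{q-2}\Lambda^{-2\sigma}Y^2\lesssim\cI$. For $|\theta|\le1$ this gives
\begin{equation}\label{tay}
\int_I\re\inp{F(u)}{u^\theta-u}\,dt=(e^{a\theta}-1)\,\cI+O\big(m^q|\theta|^{2\sigma}+\theta^2\Lambda^2\cI\big).
\end{equation}

\subsubsection{A bounded virial quantity}
Let $w=\chi(D/K)u$, $G=\mu\chi(D/K)F(u)$ and $g=L^{1/2}w$, so that $iw_t=Lw+G$. Since $L^{1/2}(w^\theta)=e^{a\theta/2}g^\theta$, a direct computation gives
\begin{equation}\label{vir}
\frac d{dt}\im\inp{w^\theta}w=2\sinh\Big(\frac{a\theta}2\Big)\re\inp{g^\theta}g+\re\inp G{w^\theta-w^{-\theta}}.
\end{equation}
Let $\psi\in C_c^\infty(-\frac12,\frac12)$ be even and nonnegative, with integral $1$. For $0<\ell\le\Lambda^{-2}$ set $\psi_\ell=\ell^{-1}\psi(\cdot/\ell)$ and
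\[
k(\theta)=\frac{\psi_\ell*\psi_\ell(\theta)}{2\sinh(a\theta/2)},\qquad \Pi f=\int\psi_\ell(\theta)e^{-a\theta/2}f^\theta\,d\theta .
\]
The function $\theta k(\theta)$ has total variation $O(1/\ell)$, and the integrals of $\sin(\tau\theta)/\theta$ over intervals are uniformly bounded. By the spectral theorem for $A$, uniformly in $\theta_0>0$,
\[
\Big|\int_{|\theta|>\theta_0}k(\theta)\im\inp{w^\theta}w\,d\theta\Big|\lesssim\ell^{-1}m^2 .
\]

We multiply \eqref{vir} by $k$ and integrate over $|\theta|>\theta_0$ and $t\in I$. By Proposition \ref{dil}, the time integral of the last term in \eqref{vir} is $O(|\theta|^\sigma)$, uniformly in $K$. So we may let $\theta_0\to0$, and then $K\to\infty$, in that term by dominated convergence. As $\theta_0\to0$, the first term on the right becomes
\[
\int\psi_\ell*\psi_\ell(\theta)\re\inp{g^\theta}g\,d\theta=\Big\|\int\psi_\ell(\theta)g^\theta d\theta\Big\|_2^2=\|L^{1/2}\Pi w\|_2^2 .
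\]
To this we apply Fatou's lemma as $K\to\infty$. Finally we insert \eqref{tay}, and use $\int k(\theta)\,2\sinh(a\theta)\,d\theta=2+O(\ell^2)$ and $m^{q-2}\ell^{2\sigma}\le1$. The result is
\begin{equation}\label{main}
\int_I\|L^{1/2}\Pi u\|_2^2\,dt+2\mu\,\cI\le C\ell^{-1}m^2+C\ell\Lambda^2\cI .
\end{equation}

\subsubsection{Conclusion}
If $\mu=1$, we take $\ell=c\Lambda^{-2}$ with $c$ small. Then \eqref{main} gives $\cI\lesssim\Lambda^2m^2$.

Let $\mu=-1$ and $m<m_*$, so that $\Lambda\sim1$. Put $\eta=1-(m/m_*)^{q-2}\sim m_*-m$. The functional $P$ is convex; in the Hartree case this holds because $|x|^{-a}$ is positive and positive definite. By \eqref{regu} and $Y^2\lesssim\cI$,
\[
\int_IP(\Pi u)\,dt\ge\cI-CY\,\Omega(u,\ell)\ge(1-C\ell)\,\cI-C\ell^{-1}m^2 .
\]
Also $\|\Pi u\|_2\le(1+C\ell)m$, so \eqref{GN} yields
\[
\|L^{1/2}\Pi u\|_2^2\ge2(1+\eta)(1-C\ell)P(\Pi u).
\]
For small $\ell$, \eqref{main} therefore implies $\eta\,\cI\le C\ell^{-1}m^2+C\ell\,\cI$. Taking $\ell=c\eta$, we get $\cI\lesssim\eta^{-2}m^2$.

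In both cases the bound does not depend on $I$. Theorem \ref{thm2} now follows from $Y^2\lesssim m^{q-2}\cI$ and \eqref{fin}. \qed

\end{document}
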